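\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Length}{\mathrm{Length}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\otp}{\mathrm{otp}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\cD}{\mathcal D}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\rest}{\restriction}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{remark}[theorem]{Remark}

\title{Length of Boolean algebras, ultraproducts and one measurable cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that having an ultraproduct of Boolean algebras whose length is below
the ultraproduct of the lengths is equiconsistent with a measurable cardinal.
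The example is an ultrapower, and GCH holds in the model. For the lower bound
we complete a theorem of Donder: if there is no inner model with a measurable
cardinal, then every uniform ultrafilter is regular.
\end{abstract}

\maketitle

\section{Introduction}

Length is one of the cardinal invariants of Boolean algebras studied in Monk
\cite{Mo}; see Definition \ref{def}. For an ultrafilter $\cD$ on $\kappa$ and
Boolean algebras $B_i$, consider the inequality
\[
(*)\qquad \Big|\prod_{i<\kappa}\Length(B_i)/\cD\Big|\le
\Length\Big(\prod_{i<\kappa}B_i/\cD\Big).
\]
It holds when $\cD$ is regular (Peterson \cite{Pe}), and there are ZFC examples
in which it is strict (see Garti and Shelah \cite{GS}). Magidor and Shelah
\cite{MS} forced a failure of $(*)$. They start from a cardinal $\mu$ which is
$\lambda^+$-hypermeasurable for an inaccessible $\lambda>\mu$, and the singular
cardinals hypothesis fails in their model. Starting from still larger cardinals,
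Shelah and Spinas \cite{SS} and Shelah \cite{Sh} treated other invariants, and
\cite{Sh} also has examples with $\kappa=\aleph_1$.

Here we find the exact consistency strength of the failure of $(*)$: it is one
measurable cardinal (Conclusion \ref{final}). In our model GCH holds, and all
the $B_i$ are the same algebra, whose length is the first inaccessible
(Theorem \ref{main} and Proposition \ref{algebra}). The same holds for
cellularity.

The lower bound needs a new result on ultrafilters. Assume that there is no
inner model with a measurable cardinal, and let $K$ be the Dodd--Jensen core
model. Donder \cite{Do} proved that a uniform ultrafilter on $\kappa$ is then
regular if $\kappa$ is singular, or if $\kappa$ is regular and
$\kappa^{+K}=\kappa^+$. In the remaining case he obtained
$(\omega,\tau)$-regularity for all $\tau<\kappa$. Deiser and Donder \cite{DD}
settled $\kappa=\aleph_1$. The general question is recorded as open in Lipparini
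\cite[after Theorem 1.6]{Li}. Theorem \ref{regular} answers it.

The closest precedent for Theorem \ref{main} is due to Jin and Shelah \cite{JS},
who obtained $\lambda$-like ultrapowers of $\omega$ from a measurable. To refute
$(*)$ one needs inaccessibles in place of $\omega$. Our forcing is of the
Kunen--Paris type \cite{KP}. The idea of building an ultrafilter that
concentrates on a small part of each maximal antichain appears in
\cite{FMS,Hu,JS}. The algebra in Proposition \ref{algebra}, and the pressing
down argument there, come from \cite{MS}. In Section 3 we use descending
sequences of functions in the manner of Ketonen \cite{Ke} and Kanamori
\cite{Ka}, Todorcevic's walks \cite{To}, and the tree of collapsing levels from
Jensen's construction of square sequences (cf.\ \cite{SZ}). Deriving regularity
from square-like structure in $K$ is Donder's idea.

\section{The main result}

\begin{definition}\label{def}
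\begin{enumerate}
\item $\Length(B)$ is the supremum of the cardinalities of chains in the Boolean
algebra $B$. The cellularity $c(B)$ is the supremum of the cardinalities of sets
of pairwise disjoint elements.
\item A linear order is \emph{$\lambda$-like} if it has cardinality $\lambda$ and
each element has fewer than $\lambda$ predecessors.
\item An ultrafilter on $\kappa$ is \emph{regular} if it has members $X_\alpha$
($\alpha<\kappa$) such that each $i<\kappa$ lies in only finitely many of them.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
Assume GCH. Let $\kappa$ be measurable and let $\theta<\kappa$ be inaccessible.
There is a forcing extension, preserving cofinalities and GCH and adding no
subsets of $\theta$, in which some uniform ultrafilter $\cD$ on $\kappa$
satisfies:
\begin{enumerate}
\item[$(\alpha)$] $\theta^\kappa/\cD$ is $\kappa^+$-like, and
$|\omega^\kappa/\cD|=\kappa$;
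\item[$(\beta)$] $\theta^\kappa/\cD$ has an increasing cofinal sequence
$\langle d_\alpha:\alpha<\kappa^+\rangle$ with
$d_\alpha=\sup_{\alpha'<\alpha}d_{\alpha'}$ whenever $\cf(\alpha)=\kappa$.
\end{enumerate}
\end{theorem}

\begin{proof}
Jensen's forcing for $\square_\kappa$ preserves cofinalities and GCH and adds no
$\kappa$-sequences. So we may fix a $\square_\kappa$-sequence
$\langle C_\alpha:\alpha<\kappa^+\text{ limit}\rangle$. Let $j:V\to M$ be the
ultrapower by a normal measure on $\kappa$.

For inaccessible $\gamma>\theta$, let $\bQ_\gamma$ consist of the partial
functions from $\gamma^+$ to $\theta$ of size $<\gamma$. Let $\bP$ be the Easton
support iteration of the $\bQ_\gamma$ for $\gamma<\kappa$, and let $G$ be
generic. Cofinalities and GCH are preserved, no subset of $\theta$ is added, and
$\kappa$ remains Mahlo. Our model is $V[G]$, and from now on we work there. Put
$\bQ=\bQ_\kappa$.

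Let $g:\kappa^+\to\theta$ be $\bQ$-generic. In $V[G][g]$ the part of $j(\bP)$
after stage $\kappa$ is $\kappa^+$-closed, and only $\kappa^+$ of its maximal
antichains lie in $M[G][g]$. So we can build a generic $H$ for it there, and lift
$j$ to $V[G]\to M[G][g][H]$. Fix a $\bQ$-name $\dot\jmath$ for such a lifting.
Let $g_\gamma$ be the generic function added at stage $\gamma$, and let
$h_\alpha\in V$ represent $\alpha<\kappa^+$ in $M$. The function
$f_\alpha(\gamma)=g_\gamma(h_\alpha(\gamma))$, taken to be $0$ where undefined,
satisfies
\begin{equation}\label{coord}
\Vdash_{\bQ}\ \dot\jmath(f_\alpha)(\kappa)=\dot g(\alpha).
\end{equation}

We first build the intended ultrapower as an abstract model, by the method of
Chang's two cardinal theorem (see \cite[\S7.2]{CK}).

\begin{claim}\label{chang}
$(V_\kappa,\in)$ has a $\kappa$-saturated elementary extension $N$ such that
$(\alpha)$ and $(\beta)$ hold with $\theta^N$ and $\omega^N$ in place of the
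ultrapowers.
\end{claim}

\begin{proof}[Proof of the Claim]
We consider models of cardinality $\kappa$ of the theory of
$(V_\kappa,\in,\theta)$. There is a saturated one, unique up to isomorphism. Call
$S'\succ S$ an \emph{end extension} if $\theta^S$ is an initial segment of
$\theta^{S'}$.

Choose $Y\prec(V_\kappa,\in,\theta)$ with $Y\cap\theta\in\theta$, and take a
saturated model of cardinality $\kappa$ of the theory of
$(V_\kappa,\in,\theta,Y)$. Its reduct and its $Y$-part are both saturated. Hence
every saturated $S$ has a saturated end extension in which $\theta^S$ is the set
of predecessors of an element.

Next let $S$ be the union of an end extension chain of fewer than $\kappa$
saturated models, and let $a\in\theta^S$ belong to a model $S_0$ of the chain.
As $\theta$ is a strong limit, $S_0$ has a bijection between $\mathcal P(a)$ and
an ordinal below $\theta$. So every subset of $a$ in $S$ belongs to $S_0$.
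Consequently $S$ realizes every type over fewer than $\kappa$ parameters which
contains the formula $x<a$.

Now build an elementary embedding $f$ of $S$ into a saturated $S'$ in $\kappa$
steps, considering each $y\in\theta^{S'}$ cofinally often. At each step put the
next element of $S$ into the domain. If the current $y$ is below some $f(a)$ with
$a\in\theta^S$, use the previous paragraph to put $y$ into the range. This makes
$S'$ an end extension of $S$.

So there is an end extension chain $\langle S_\alpha:\alpha<\kappa^+\rangle$ of
saturated models, continuous at points of cofinality $\kappa$, in which
$\theta^{S_\alpha}$ is the set of predecessors of some $d_\alpha\in S_{\alpha+1}$.
Let $N$ be its union. By saturation, $V_\kappa$ embeds elementarily into $S_0$
and $|\omega^N|=\kappa$.
\end{proof}

Write $X\mapsto{}^*X$ for the embedding into $N$, and list $\theta^N$ as
$\langle a_\alpha:\alpha<\kappa^+\rangle$. For $u\in[\kappa^+]^{<\kappa}$ we
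identify ${}^u\theta$ with ${}^{\otp(u)}\theta\in V_\kappa$. Then subsets of
${}^u\theta$, and the restriction maps ${}^u\theta\to{}^v\theta$, have images in
$N$. A \emph{point on $u$} is an element of ${}^*({}^u\theta)$. By elementarity,
points on $v$ and $w$ which agree on $v\cap w$ have a common extension to any
$u\supseteq v\cup w$, and this extension is unique if $u=v\cup w$.

The letter $\delta$ will denote inaccessibles in $(\theta,\kappa)$. In the
\emph{$\delta$-topology} on ${}^u\theta$, the basic open sets $[q]$ are given by
partial functions $q$ of size $<\delta$. A point on $u$ is
\emph{$\delta$-generic} if it lies in ${}^*X$ for every dense open $X$ of this
topology.

\begin{claim}\label{amalg}
Let $v,w\subseteq u$ and $|w|<\delta$. Let $x$ be a $\delta$-generic point on $v$,
and let $y$ be a point on $w$ agreeing with $x$ on $v\cap w$. For every
$X\subseteq{}^u\theta$ which is dense open in the $\delta$-topology, some point in
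${}^*X$ extends both $x$ and $y$.
\end{claim}

\begin{proof}[Proof of the Claim]
Let $X'$ be the set of $z\in{}^v\theta$ such that, for each $p\in{}^w\theta$
compatible with $z$, some member of $X$ extends $z\cup p$. It suffices to show
that $X'$ contains a dense open set.

Let $q$ be a partial function on $v$ of size $<\delta$. We may assume that its
domain includes $v\cap w$. Go through the fewer than $\delta$ many
$p\in{}^w\theta$ compatible with $q$. At the step for $p$, choose
$r\supseteq q\cup p$ of size $<\delta$ with $[r]\subseteq X$, and replace $q$ by
$r\rest v$. Take unions at limits. The final $q$ has size $<\delta$, and
$[q]\subseteq X'$.
\end{proof}

\begin{claim}\label{points}
There are points $x_u$ on $u$, for $u\in[\kappa^+]^{<\kappa}$, coherent under
restriction, such that $x_{\{\alpha\}}$ has value $a_\alpha$ and:
\begin{enumerate}
\item[$(\dagger)$] for every dense open $O\subseteq\bQ$ there is $u$ with
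$x_u\in{}^*(O\cap{}^u\theta)$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the Claim]
For each $\alpha<\kappa^+$ fix a filtration
$\langle u^\alpha_\xi:\xi<\kappa\rangle$ of $\alpha$, that is, a continuous
increasing sequence of sets of size $<\kappa$ with union $\alpha$. Any two
filtrations of a set agree on a club. By induction on $\alpha$ we define $x_u$ for
$u\subseteq\alpha$, and a club $E_\alpha\subseteq\kappa$ such that
$x_{u^\alpha_\delta}$ is $\delta$-generic for every inaccessible
$\delta\in E_\alpha$. The case $\alpha=0$ is trivial.

\emph{Successor steps.} Let $x_{u\cup\{\alpha\}}$ be the unique point which extends
$x_u$ and has value $a_\alpha$ at $\alpha$. By Claim \ref{amalg} it is
$\delta$-generic if $x_u$ is.

\emph{Limits of cofinality $<\kappa$.} Put
$v^\alpha_\xi=\bigcup_{\gamma\in C_\alpha}u^\gamma_\xi$; this is a filtration of
$\alpha$. Call $\delta$ \emph{good for $\alpha$} if $\delta\in E_\gamma$ for all
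$\gamma\in C_\alpha$, and $u^{\gamma'}_\delta\cap\gamma=u^\gamma_\delta$ for all
$\gamma<\gamma'$ in $C_\alpha$. In that case
$v^\alpha_\delta\cap\gamma=u^\gamma_\delta$ for $\gamma\in C_\alpha$.

By recursion on $\xi\in[\otp(C_\alpha),\kappa)$ choose a point on $v^\alpha_\xi$.
We require it to extend the points chosen earlier in this recursion, and also
$x_{v^\alpha_\xi\cap\gamma}$ for all $\gamma\in C_\alpha$. If $\xi$ is an
inaccessible good for $\alpha$, and all the earlier sets in this recursion have
size $<\xi$, we also require it to be $\xi$-generic.

There are fewer than $\kappa$ requirements. Finitely many of them reduce to one
earlier point, one $\gamma$, and at most one dense open set. These can be
satisfied together, by Claim \ref{amalg} when a dense open set is present. So by
saturation the point exists. Taking restrictions defines all the $x_u$, and we
obtain $E_\alpha$. The first step of the recursion also gives:
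\begin{enumerate}
\item[$(\ddagger)$] if $\otp(C_\alpha)=\delta$ and $\delta$ is good for $\alpha$,
then $x_{v^\alpha_\delta}$ is $\delta$-generic.
\end{enumerate}

\emph{Limits of cofinality $\kappa$.} The points are already defined. Let
$\langle\alpha_\xi:\xi<\kappa\rangle$ enumerate $C_\alpha$ increasingly. For a
limit $\delta$ we have $C_{\alpha_\delta}=\{\alpha_\xi:\xi<\delta\}$. By diagonal
intersection there is a club whose inaccessible members $\delta$ are good for
$\alpha_\delta$ and satisfy
$u^\alpha_\delta=\bigcup_{\xi<\delta}u^{\alpha_\xi}_\delta=
v^{\alpha_\delta}_\delta$. By $(\ddagger)$ this club serves as $E_\alpha$.

Finally let $O$ be dense open. By the $\kappa^+$-c.c.\ there is $\alpha<\kappa^+$
such that $O$ is dense among the conditions with domain inside $\alpha$. As
$\kappa$ is Mahlo, there is an inaccessible $\delta\in E_\alpha$ with the
following property. For each $\xi<\delta$ we have $|u^\alpha_\xi|<\delta$, and
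every condition with domain inside $u^\alpha_\xi$ has an extension in $O$ with
domain inside $u^\alpha_{\xi'}$ for some $\xi'<\delta$. For $u=u^\alpha_\delta$, the
set $O\cap{}^u\theta$ then contains a dense open set of the $\delta$-topology.
This gives $(\dagger)$.
\end{proof}

Say that a sentence $\varphi$ of the forcing language is \emph{accepted} if
$x_u\in{}^*\{p\in{}^u\theta:p\Vdash\varphi\}$ for some $u$. The same then holds for
all larger $u$. So the accepted sentences are consistent, and closed under
conjunction and forced consequence. By $(\dagger)$, each sentence or its negation
is accepted. Therefore
\[
\cD=\{X\subseteq\kappa:\text{``}\kappa\in\dot\jmath(X)\text{'' is accepted}\}
\]
is a uniform ultrafilter.

Given $f:\kappa\to\theta$, let $F_u$ be the partial function sending
$p\in{}^u\theta$ to the value, if any, that $p$ decides for
$\dot\jmath(f)(\kappa)$. By $(\dagger)$, ${}^*F_u(x_u)$ is defined for all large
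enough $u$. It does not depend on $u$; call it $h(f)$. We have $f<_\cD f'$ iff
$h(f)<h(f')$, and $f=_\cD f'$ iff $h(f)=h(f')$. Also $h$ sends the constant $\omega$
to ${}^*\omega$. By (\ref{coord}), $h(f_\alpha)=a_\alpha$. So $h$ induces an
isomorphism from $\theta^\kappa/\cD$ onto $\theta^N$, and Claim \ref{chang} finishes
the proof.
\end{proof}

\begin{proposition}\label{algebra}
Let $\theta<\kappa$ be inaccessible, and let $\cD$ satisfy $(\alpha)$ and $(\beta)$.
There is a Boolean algebra $B$ with $\Length(B)=c(B)=|B|=\theta$ such that
\[
\Length(B^\kappa/\cD)=c(B^\kappa/\cD)=\kappa<\kappa^+=|\theta^\kappa/\cD|.
\]
\end{proposition}

\begin{proof}
Let $B$ be the free product of the interval algebras of the nonzero ordinals below
$\theta$. Let $B_\gamma$ be the subalgebra generated by the first $\gamma$ factors.
The assertion about $B$ is clear. Since $|\omega^\kappa/\cD|=\kappa$, both
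invariants of $B^\kappa/\cD$ are at least $\kappa$.

Say that $b$ \emph{splits} $a$ if $a\wedge b$ and $a-b$ are both nonzero. If
$b\in B\setminus B_\gamma$, then there is a nonzero $a\in B_\gamma$ such that $b$
splits every nonzero $a'\le a$ in $B_\gamma$. To see this, write
$b=\bigvee_m a_m\wedge c_m$, with the $a_m\in B_\gamma$ nonzero and disjoint and
the $c_m$ generated by the remaining factors. Take $a=a_m$ for an $m$ with
$c_m\ne0,1$. By {\L}o\'s's theorem the same holds in $B^\kappa/\cD$, for the
corresponding subalgebras $B^*_d$ ($d\in\theta^\kappa/\cD$). By $(\alpha)$, each
$B^*_d$ has cardinality at most $\kappa$.

Let $X\subseteq B^\kappa/\cD$ have cardinality $\kappa^+$. For each $\alpha$ of
cofinality $\kappa$ choose $b_\alpha\in X\setminus B^*_{d_\alpha}$, and a witness
$a_\alpha\in B^*_{d_\alpha}$ as above. By $(\beta)$, $a_\alpha\in B^*_{d_{\alpha'}}$
for some $\alpha'<\alpha$. By Fodor's lemma, $a_\alpha$ has a fixed value $a$ on a
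stationary set. Choose $\alpha_1<\alpha_2$ in this set with
$b_{\alpha_1}\in B^*_{d_{\alpha_2}}$. Then $b_{\alpha_1}$ splits $a$, and
$b_{\alpha_2}$ splits both pieces. So these two members of $X$ are neither
comparable nor disjoint.
\end{proof}

\section{The lower bound}

In this section we assume that there is no inner model with a measurable cardinal.

For fine structure we follow Zeman \cite[Chapters 1--7]{Ze}. We write $P|\nu$ for
the part of the premouse $P$ below $\nu$, without a top measure. The critical point
of a measure with index $\nu$ is the largest cardinal of $P|\nu$. A \emph{level} of
$P$ is an initial segment, with its top measure if it has one; $P$ is a level of
itself. \emph{Definable} means $\Sigma^*$-definable with parameters. If $\mu$ is the
largest cardinal of $P$, then $\mu^{+P}$ is the height of $P$. We call $\beta$
\emph{singular over $P$} if some function definable over $P$ maps a bounded subset
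of $\beta$ cofinally into $\beta$.

Besides the basic properties of iterations and the solidity of mice, we quote the
following standard facts; see \cite{DJ,Ze}.

\begin{enumerate}
\item[(K1)] $K$ satisfies GCH and has no total measures. Every uncountable set of
ordinals is contained in a member of $K$ of the same cardinality. There is no
nontrivial elementary embedding of $K$ into an inner model.

\item[(K2)] (Universality.) A mouse without total measures does not move in its
coiteration with $K$, and is a level of the resulting iterate of $K$. If $\mu$ is a
cardinal of both $K$ and a premouse $P$ which extends $K|\mu^{+K}$ and is iterable
above $\mu$, then every subset of $\mu$ definable over $P$ is in $K$.

\item[(K3)] (Comparison.) Let $P$ and $R$ be mice with $P|\gamma=R|\gamma$.
\begin{enumerate}
\item Suppose that $\gamma$ is a limit of cardinals of both, $R$ is sound, and
$\rho_\omega(R)=\gamma$. Then either $R$ is a proper level of $P$, or every subset of
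$\gamma$ definable over $P$ is definable over $R$.
\item Suppose that $\gamma=\mu^{+P}=\mu^{+R}$, and that both mice are sound above
$\mu$ and have $\rho_\omega\le\mu$. Then $P=R$.
\end{enumerate}

\item[(K4)] (Interpolation, with the iterability clause of condensation.) Let the
mouse $P$ be sound above $\beta$. Suppose that $\beta$ is singular over $P$, but not
by a function in $P$, and let $n$ be least such that a $\Sigma_1^{(n)}$ function
witnesses this. Let $P,\beta\in Y\prec H(\Omega)$, with $\Omega$ large and
$\gamma=\sup(Y\cap\beta)<\beta$. Then there are a mouse $P_Y$ and a
$\Sigma_0^{(n)}$-preserving map $\sigma_Y:P_Y\to P$ which is the identity on $\gamma$
and sends $\gamma$ to $\beta$ (if $\beta$ is the height of $P$, then $\gamma$ is the
height of $P_Y$). Its range consists of the values $f(a)$, where $a<\gamma$ and
$f\in Y$ is a function in $P$ or, for $n>0$, a good $\Sigma_1^{(n-1)}(P)$ function.
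True $\Sigma_1^{(n)}$ statements about members of $Y\cap P$ hold of their preimages in
$P_Y$. In particular $\gamma$ is singular over $P_Y$.
\end{enumerate}

We note a consequence of (K2). Let $Q$ be a mouse without total measures. In its
coiteration with $K$, every step that does not drop uses the least total measure of
the current model. Otherwise a total measure of smaller index would survive as a
total measure of $Q$. The same applies to the truncated model at a drop. Since there
are finitely many drops, the iteration is determined by finitely many ordinals. Hence
\begin{equation}\label{inK}
Q\in K.
\end{equation}

\begin{definition}\label{tree}
Let $\mu$ be a cardinal of a mouse $N$ which is sound above $\mu$ and has
$\rho_\omega(N)\le\mu$. Let $S$ be the closed set of limits of heights of proper
levels $R$ of $N$ with $\rho_\omega(R)=\mu$.

For $\gamma\in S$, let $N_\gamma$ be the least level of height $\ge\gamma$ with
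$\rho_\omega\le\mu$. Let $n_\gamma$ be the $n$ with
$\rho_{n+1}(N_\gamma)\le\mu<\rho_n(N_\gamma)$, and let $p_\gamma$ be the part of the
standard parameter of $N_\gamma$ above $\mu$.

Put $\bar\gamma\prec\gamma$ if $\bar\gamma<\gamma$, $n_{\bar\gamma}=n_\gamma=n$, and
there is a $\Sigma_0^{(n)}$-preserving $\sigma:N_{\bar\gamma}\to N_\gamma$ with
$\ran(\sigma)\cap\gamma=\bar\gamma$ and $\sigma(p_{\bar\gamma})=p_\gamma$. For a
cardinal $\mu$ of $K$ we define $S$ and $\prec$ below $\mu^{+K}$ in the same way.
\end{definition}

\begin{proposition}\label{square}
\begin{enumerate}
\item The relation $\prec$ is transitive, and it linearly orders the predecessors of
each $\gamma\in S$.
\item If $\gamma\in S$ has uncountable cofinality, then its predecessors contain a
club in $\gamma$.
\item In the case of $K$, if $\mu^{+K}$ has uncountable cofinality, then no
$\prec$-chain in $V$ is cofinal in $\mu^{+K}$.
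\end{enumerate}
\end{proposition}

\begin{proof}
(1) Transitivity is clear. Each $N_\gamma$ is generated from $\mu\cup p_\gamma$ by its
canonical $\Sigma_1^{(n)}$ Skolem function. So the map $\sigma$ witnessing
$\bar\gamma\prec\gamma$ is unique. Its range consists of those values of the Skolem
function of $N_\gamma$ on $\mu\cup p_\gamma$ which have a witness below
$\sup\sigma[\rho_n(N_{\bar\gamma})]$. Thus, if $\sigma_1,\sigma_2$ belong to
predecessors $\gamma_1<\gamma_2$ of $\gamma$, their ranges are comparable under
inclusion. The first must be the smaller, and $\sigma_2^{-1}\sigma_1$ witnesses
$\gamma_1\prec\gamma_2$.

(2) Apply (K4) to $P=N_\gamma$ and $\beta=\gamma$; here $n=n_\gamma$. Let
$\bar\gamma=\sup(Y\cap\gamma)$. The model $Y$ contains $p_\gamma$, solidity witnesses
for it, and surjections from $\mu$ onto cofinally many ordinals below $\bar\gamma$. So
$P_Y$ is generated by $\mu$ together with $\bar p=\sigma_Y^{-1}(p_\gamma)$, and it has
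generalized solidity witnesses for $\bar p$. Hence $P_Y$ is sound above $\mu$, and
$\bar p$ is its standard parameter above $\mu$. By (K3)(b), $P_Y=N_{\bar\gamma}$, so
$\bar\gamma\prec\gamma$. A continuous chain of models $Y$ of size $<\cf(\gamma)$ gives
the club.

(3) Let $P$ be the direct limit of the levels along a cofinal chain. Every countable
subset of $P$ lies in the range of one of the limit maps. So $P$ is a well-founded
premouse, iterable above $\mu$. It extends $K|\mu^{+K}$, and it is generated from
$\mu$ and a parameter. Thus a subset of $\mu$ definable over $P$ codes a surjection
from $\mu$ onto $\mu^{+K}$. This contradicts (K2).
\end{proof}

\begin{theorem}\label{regular}
If there is no inner model with a measurable cardinal, then every uniform ultrafilter
on an infinite cardinal is regular.
\end{theorem}

\begin{proof}
Suppose that $\cD$ is a nonregular uniform ultrafilter on $\kappa$. Then
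$\kappa>\omega$. Put $\lambda=\kappa^+$. By the theorem of Donder quoted in the
introduction, $\kappa$ is regular and $\kappa^{+K}<\lambda$.

\begin{claim}
We may assume that $\cD$ contains every club.
\end{claim}

\begin{proof}[Proof of the Claim]
For a club $C$ put $s_C(i)=\sup(C\cap i)$. Suppose that no $s_C$ is $\cD$-least. Then
there is a decreasing sequence of clubs $C_\alpha$ ($\alpha<\kappa$) such that each
set $\{i:s_{C_{\alpha+1}}(i)<s_{C_\alpha}(i)\}$ is in $\cD$. Every $i$ lies in only
finitely many of these sets, contradicting nonregularity. So some $s_C$ is least.
The image of $\cD$ under it contains every club and is nonregular.
\end{proof}

Let $j:V\to M=V^\kappa/\cD$ be the ultrapower, which may be ill-founded, and let
$\delta=[\mathrm{id}]$. We call the members of $M$ \emph{internal}. Nonregularity says
that no $M$-finite set contains $j(\alpha)$ for all $\alpha<\kappa$.

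Given $x\in H(\lambda)$, choose a transitive $T\prec H(\lambda)$ of size $\kappa$ with
$x\in T$. Choose a filtration $\langle T_i:i<\kappa\rangle$ of $T$ by elementary
submodels, and let $t_i$ be the transitive collapse of $T_i$. Put
\[
k(x)=[i\mapsto t_i(x)].
\]
Different choices agree on a club. So $k:H(\lambda)\to M$ is well defined and
$\Sigma_0$-elementary. It agrees with $j$ on $\kappa$, and $k(\kappa)=\delta$. The
ordinals $k(\nu)$, $\nu<\lambda$, are represented by functions
$f_\nu:\kappa\to\kappa$ which increase modulo clubs.

The maps $t_i^{-1}$ give an internal elementary embedding $\pi_T:k(T)\to j(T)$ with
critical point $\delta$, and these embeddings extend one another as $T$ grows. In
particular, $k$ sends mice, and sequences of mice, to mice and sequences of mice of
$M$.

Let $e$ be an increasing map from an ordinal $\eta$ with $\cf(\eta)>\kappa$ into the
ordinals of $M$. The \emph{cut} of $e$ consists of the ordinals of $M$ which are below
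some $e(\zeta)$. A set is \emph{cofinal in the cut} if its intersection with the cut
is. Call $e$ \emph{thin} if no $M$-finite set meets $\kappa$ pairwise disjoint
intervals of the form $[e(\zeta),e(\zeta'))$.

\begin{claim}\label{thin}
\begin{enumerate}
\item Suppose that for every increasing sequence
$\langle\zeta_\alpha:\alpha<\kappa\rangle$ in $\eta$ there is an internal increasing
$\delta$-sequence $z$ with $z(j(\alpha))=e(\zeta_\alpha)$ for all $\alpha<\kappa$. Then
$e$ is thin. In particular $k\rest\lambda$ is thin.
\item If $e$ is thin, then no internal set of order type at most $\omega$ in $M$ is
cofinal in its cut.
\item Let $e$ be thin, and let $\zeta^*<\eta$ have cofinality $\kappa$. Suppose that
two internal sets of ordinals are both cofinal in the initial segment determined by
$e[\zeta^*]$. Then for each $\zeta<\zeta^*$ they have a common limit point in
$(e(\zeta),e(\zeta^*)]$.
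\end{enumerate}
\end{claim}

\begin{proof}[Proof of the Claim]
(1) If an $M$-finite set $s$ meets every $[e(\zeta_\alpha),e(\zeta_{\alpha+1}))$, then
$\{\xi:s\cap[z(\xi),z(\xi+1))\ne\emptyset\}$ is $M$-finite and contains every
$j(\alpha)$. For $k$, take $z=k(\langle\zeta_\alpha:\alpha<\kappa\rangle)$.

(2) Since $\cf(\eta)>\kappa$, a proper initial segment of such a set would already meet
$\kappa$ disjoint intervals.

(3) Choose increasing $\zeta_\alpha<\zeta^*$ ($\alpha<\kappa$), with $\zeta_0=\zeta$,
such that both sets meet each $(e(\zeta_\alpha),e(\zeta_{\alpha+1}))$. In $M$, start at
$e(\zeta)$ and move alternately to the next element of the first set and of the second.
No step jumps over one of these intervals. So if the process stopped, or reached
$e(\zeta^*)$, after $M$-finitely many steps, thinness would fail. The supremum of the
resulting internal $\omega$-sequence is as required.
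\end{proof}

\begin{claim}\label{lub}
The set $k[\lambda]$ has a least upper bound $\beta$ in $M$, and $\cf^M(\beta)>\omega$.
\end{claim}

\begin{proof}[Proof of the Claim]
Suppose that there is no least upper bound. For $\alpha<\kappa$ we choose
$\nu_\alpha<\lambda$ and functions $h_\alpha\le g_\alpha$ (pointwise). They will
represent upper bounds of $k[\lambda]$, with $[h_\alpha]<[g_\alpha]$ and
\[
g_\alpha(i)=\min\big(\{\kappa\}\cup
\{h_{\alpha'}(i):\alpha'<\alpha,\ h_{\alpha'}(i)>f_{\nu_\alpha}(i)\}\big).
\]

At stage $\alpha$ take $\nu$ above all earlier $\nu_{\alpha'}$. On a club we have
$f_\nu(i)\ge f_{\nu_{\alpha'}}(i)$ for all $\alpha'<\alpha$. For such $i$, the values
$h_{\alpha'}(i)$ which exceed $f_\nu(i)$ form a nonincreasing sequence, hence a finite
set $s(i)$. By Claim \ref{thin}(2) there is $\nu_\alpha>\nu$ such that every element of
$[s]$ above $k(\nu_\alpha)$ is an upper bound of $k[\lambda]$. Then $[g_\alpha]$ is an
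upper bound, and by assumption we can choose $h_\alpha$.

Now take $\nu$ above all the $\nu_\alpha$. The sets
\[
X_\alpha=\{i:f_{\nu_\alpha}(i)\le f_\nu(i)<h_\alpha(i)<g_\alpha(i)\}
\]
are in $\cD$. If $\alpha'<\alpha$ and $i\in X_{\alpha'}\cap X_\alpha$, then
$h_\alpha(i)<g_\alpha(i)\le h_{\alpha'}(i)$. So each $i$ lies in only finitely many
$X_\alpha$, a contradiction. The assertion on the cofinality follows from Claim
\ref{thin}(2).
\end{proof}

Let $\tau$ range over the ordinals in $(\kappa^{+K},\lambda)$ such that $K|\tau$ is an
elementary substructure of $K|\lambda$. Put $Q_\tau=k(K|\tau)$ and
$\bar K=\bigcup_\tau Q_\tau$. The $Q_\tau$ are mice of $M$ without total measures. Their
union $\bar K$ has height $\beta$; we do not yet know that it is internal.

If $\lambda$ is a successor cardinal of $K$, let $\mu$ be its predecessor there and put
$\mu^*=k(\mu)$. Otherwise put $\mu=\lambda$ and $\mu^*=\beta$. In both cases put
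$\eta=\mu^{+K}$. By covering, $\cf(\eta)>\kappa$.

\begin{claim}\label{mouse}
In $M$ there is a mouse $N$ with $N|\beta=\bar K$, in which $\mu^*$ is a cardinal, which
is sound above $\mu^*$, and which has $\rho_\omega(N)\le\mu^*$. Moreover, one of the
following holds.
\begin{enumerate}
\item[(a)] $\beta$ is singular over $N$, but not by a function in $N$.
\item[(b)] $\mu^*=\beta$, and $N$ is an iterate of limit length, without drops, of a
sound mouse $P_0$ by its least total measure. The critical points used are cofinal in
$\beta$, and the first of them is at least $\rho_\omega(P_0)$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the Claim]
It suffices to obtain either (b), or a mouse $P$ with $P|\beta=\bar K$ which is sound
above $\mu^*$ and over which $\beta$ is singular. In the second case the least level of
$P$ of height $\ge\beta$ over which $\beta$ is singular satisfies (a) and the other
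requirements.

Let $\mathcal I_\tau$ be the part of the coiteration of $K^M$ with $Q_\tau$ that uses
indices below $k(\tau)$. By (K2) only $K^M$ moves. For $\tau<\tau'$, $\mathcal I_\tau$ is
an initial segment of $\mathcal I_{\tau'}$.

\emph{Case 1: every $\mathcal I_\tau$ is trivial.} Then $\bar K=K^M|\beta$. If $\beta$ is
singular in $K^M$, a level of $K^M$ serves as $P$. We show that it cannot be regular
there.

Suppose it is. Then $k(\kappa^{+K})$ is the successor of $\delta$ in $K^M$. So the
embeddings $\pi_T$, for large $T$, all induce the same internal $K^M$-ultrafilter $U$ on
$\delta$. Work in $M$. By (K1) the ultrapower of $K$ by $U$ is ill-founded. Let ordinal
valued functions $g_n\in K$ ($n<\omega$) witness this.

For a large regular $\Omega$, let $Q$ be the transitive collapse of the Skolem hull of
$(\delta+1)\cup\{g_n:n<\omega\}$ in $K|\Omega$. By (\ref{inK}), $Q\in K$. Also $Q$ is the
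union of countably many of its own elements, each of size at most $\delta$ in $Q$. Since
$\beta$ is regular in $K$ and has uncountable cofinality, the height of $Q$ is below
$\beta$.

Thus $Q\in K^M|\beta$, and so $Q\in k(T)$ for some large $T$. If $\bar g_n$ is the
collapse of $g_n$, then $\langle\pi_T(\bar g_n)(\delta):n<\omega\rangle$ is an internal
infinite descending sequence of ordinals. This is a contradiction.

\emph{Case 2: some $\mathcal I_\tau$ is nontrivial.} Its first step drops, since $K^M$
has no total measures. The indices at which $\mathcal I_\tau$ drops form an $M$-finite
set. By thinness this set is the same for all large $\tau$. Let $P_0$ be the level to
which the last drop truncates.

In $M$, iterate $P_0$ by its least total measure through all the ordinals. Call the models
$P_\xi$ and the critical points $c_\xi$. Then $\rho_\omega(P_0)\le c_0<\beta$. Each $P_\xi$
is generated by $c_0\cup\{c_\zeta:\zeta<\xi\}$ and its standard parameter.

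By the observation before (\ref{inK}), every long enough $\mathcal I_\tau$ follows this
iteration after the last drop. Its last model extends $Q_\tau$, and so has no total
measure with index below $k(\tau)$. Hence all later $P_\xi$ extend $Q_\tau$ as well. It
follows that $P_\xi|\beta=\bar K$ for all $\xi\ge\beta$. Since $c_0$ is then a cardinal of
$\bar K$, we have $c_0\le\mu^*$.

Let $\xi$ be least with $c_\xi\ge\mu^*$. The model $P_\xi$ agrees with all later ones below
$c_\xi^{+P_\xi}$. This ordinal is a cardinal in them and exceeds $\mu^*$, so it is at least
$\beta$. Thus $P_\xi|\beta=\bar K$, and $P_\xi$ is sound above $\mu^*$. If $\mu^*=\beta$ and
$\xi$ is a limit ordinal, then (b) holds. Otherwise $P_\xi$ is generated by a bounded subset
of $\beta$ and a parameter, so $\beta$ is singular over it.
\end{proof}

\begin{claim}\label{embed}
There is a map $e:K|\eta\to N$ such that $e(\mu)=\mu^*$, $e\rest\eta$ is thin, and each
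proper level $R$ of $K|\eta$ is mapped elementarily into the proper level $e(R)$ of $N$.
\end{claim}

\begin{proof}[Proof of the Claim]
If $\eta=\lambda$, take $e=k\rest(K|\lambda)$. So assume that $\mu=\lambda$ and
$\mu^*=\beta$.

In $M$ there are a club $C\subseteq\beta$, mice $N^\gamma$, and embeddings
$\sigma^\gamma:N^\gamma\to N$ for $\gamma\in C$, with the following properties. The map
$\sigma^\gamma$ is the identity on $\gamma$ and sends $\gamma$ to $\beta$. The ranges
increase continuously. Finally,
\begin{enumerate}
\item[$(\circ)$] either $\gamma$ is singular over $N^\gamma$, or
$\rho_\omega(N^\gamma)<\gamma$.
\end{enumerate}
In case (a), apply (K4) to a continuous chain of models of size $<\cf(\beta)$. In case (b),
take the earlier iterates, their critical points other than the first, and the iteration
maps.

For a sound mouse $R$, let $\Th(R)\subseteq\rho_\omega(R)$ be the canonical code of its first
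order theory with parameters below $\rho_\omega(R)$. Every element of $R$ is first order
definable from such parameters, so $\Th(R)$ determines $R$. For $A\subseteq\lambda$ put
$k(A)=\bigcup_{\nu<\lambda}k(A\cap\nu)$. This is a subset of $\beta$ whose proper initial
segments are internal.

Fix a level $R$ of $K$, of height $>\lambda$, with $\rho_\omega(R)=\lambda$. Put $A=\Th(R)$.
We show:
\begin{equation}\label{capture}
\text{some proper level $R^*$ of $N$ has $\rho_\omega(R^*)=\beta$ and $\Th(R^*)=k(A)$.}
\end{equation}

Let $F$ be the club of $\nu<\lambda$ for which the Skolem hull of $\nu$ in $R$ meets
$\lambda$ in $\nu$. The collapse $R_\nu$ of this hull is a sound mouse extending $K|\nu$,
with $\rho_\omega(R_\nu)=\nu$ and $\Th(R_\nu)=A\cap\nu$. The ordinal $\nu$ is a limit cardinal
of $R_\nu$, and it is not singular over $R_\nu$. Apply $k$ to the initial segments of this
sequence. For each $\gamma\in k(F)$ we get a mouse $R_\gamma$ of $M$ with the corresponding
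properties; it extends $N|\gamma$ and has theory $k(A)\cap\gamma$.

Let $C'$ be the set of common limit points of $C$ and $k(F)$ below $\beta$. It is closed, and
its proper initial segments are internal. By Claim \ref{thin}(3) it is cofinal in $\beta$.

Let $\gamma\in C'$. By $(\circ)$, some subset of $\gamma$ is definable over $N^\gamma$ but not
over $R_\gamma$. By (K3)(a), $R_\gamma$ is a proper level of $N^\gamma$. Therefore
$\ran(\sigma^\gamma)$ contains a level with projectum $\beta$ whose theory agrees with $k(A)$
below $\gamma$. Let $r(\gamma)\in C$ be least such that $\ran(\sigma^{r(\gamma)})$ contains
such a level. By continuity $r(\gamma)<\gamma$. The proper initial segments of $r$ are
internal.

Suppose that (\ref{capture}) fails, and fix $\gamma'\in C$. Distinct levels with projectum
$\beta$ in $\ran(\sigma^{\gamma'})$ have theories which differ below $\gamma'$. So at most one
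of these theories agrees with $k(A)$ below $\gamma'$, and that one disagrees with $k(A)$
somewhere below $\beta$. Hence $r(\gamma)>\gamma'$ for all large enough $\gamma\in C'$.

We can therefore choose increasing $\nu_\alpha<\lambda$ ($\alpha<\kappa$) such that $C'$ meets
$[k(\nu_\alpha),k(\nu_{\alpha+1}))$, and $r(\gamma)\ge k(\nu_\alpha)$ whenever $\gamma\in C'$
and $\gamma\ge k(\nu_{\alpha+1})$. Take $\gamma_0\in C'$ above all the $k(\nu_\alpha)$. In $M$
put
\[
\gamma_{m+1}=\max\big(C'\cap(r(\gamma_m)+1)\big)
\]
for as long as this is defined. The sequence is decreasing, hence $M$-finite. If
$\gamma_m\ge k(\nu_{\alpha+2})$, then $\gamma_{m+1}$ is defined and is at least
$k(\nu_\alpha)$. So the sequence meets every interval $[k(\nu_\alpha),k(\nu_{\alpha+2}))$. This
contradicts thinness, and (\ref{capture}) is proved.

By (\ref{capture}), $k\rest\lambda$ extends uniquely to an elementary embedding $R\to R^*$. If
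$R_1$ is a proper level of $R_2$, then $\Th(R_1)$ is computed from $\Th(R_2)$ and a parameter
below $\lambda$, by a rule that commutes with $k$. So these embeddings cohere. Let $e$ be their
union.

It remains to check thinness. An increasing $\kappa$-sequence in $\eta$ lies in one such $R$.
There it is defined by a $\kappa$-sequence $s$ of codes below $\lambda$. The ordinals defined in
$R^*$ by the codes in $k(s)$ form an internal increasing $\delta$-sequence, as required in Claim
\ref{thin}(1).
\end{proof}

We now reach a contradiction. Apply Definition \ref{tree} to $K,\mu$ in $V$, and to $N,\mu^*$ in
$M$. The definitions are local, so $e$ preserves and reflects both membership in $S$ and the
relation $\prec$. From now on ``the cut'' is the cut of $e\rest\eta$. The set $S$ of $N$ is
closed and cofinal in the cut, so its maximum $\gamma_0$ lies above the cut.

In $M$, choose a club $C_\gamma\subseteq\gamma$ for each nonzero $\gamma\le\gamma_0$, as follows.
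\begin{itemize}
\item $C_{\gamma+1}=\{\gamma\}$.
\item If $\gamma\notin S$ is a limit, $C_\gamma$ lies above $\sup(S\cap\gamma)$.
\item If $\gamma\in S$ has countable cofinality, $C_\gamma$ has order type $\omega$.
\item Otherwise $C_\gamma$ consists of $\prec$-predecessors of $\gamma$, by Proposition
\ref{square}(2).
\end{itemize}

\begin{claim}\label{walk}
For some $\gamma^*\le\gamma_0$ above the cut, $C_{\gamma^*}$ is cofinal in the cut.
\end{claim}

\begin{proof}[Proof of the Claim]
Suppose not. The \emph{walk to $e(\zeta)$} is the $M$-finite decreasing sequence from $\gamma_0$
to $e(\zeta)$ given by $\gamma_{m+1}=\min(C_{\gamma_m}\setminus e(\zeta))$. By Claim
\ref{thin}(2), its part inside the cut is bounded there. So it has a last term $\gamma(\zeta)$
above the cut.

The next term is an element of $C_{\gamma(\zeta)}$ which is in the cut and is at least
$e(\zeta)$. For $\zeta'\ge\zeta$, the walk to $e(\zeta')$ takes the same steps as far as
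$\gamma(\zeta)$.

Choose increasing $\zeta_\alpha$ ($\alpha<\kappa$) such that the part of
$C_{\gamma(\zeta_\alpha)}$ in the cut is bounded below $e(\zeta_{\alpha+1})$. Take $\zeta$ above
all the $\zeta_\alpha$. The $M$-finite set
\[
\{\sup(C_\gamma\cap e(\zeta)):\gamma\text{ is on the walk to }e(\zeta)\}
\]
meets every $[e(\zeta_\alpha),e(\zeta_{\alpha+1}))$. This contradicts thinness.
\end{proof}

The first two clauses in the choice of $C_{\gamma^*}$ cannot give a set cofinal in the cut. By
Claim \ref{thin}(2), neither can the third. So $C_{\gamma^*}$ consists of $\prec$-predecessors of
$\gamma^*$.

There are unboundedly many $\zeta^*<\eta$ of cofinality $\kappa$, in the set $S$ of $K$, such
that $C_{\gamma^*}$ is cofinal in the initial segment determined by $e[\zeta^*]$. Fix one.
Proposition \ref{square}(2), applied inside $K$, gives a club $E\in K|\eta$ of predecessors of
$\zeta^*$. Then $e(E)$ is an internal club of predecessors of $e(\zeta^*)$.

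Let $\zeta\in E$. By Claim \ref{thin}(3), $C_{\gamma^*}$ and $e(E)$ have a common limit point
$\gamma$ with $e(\zeta)<\gamma\le e(\zeta^*)$. Thus $\gamma\prec\gamma^*$ and
$\gamma\preceq e(\zeta^*)$. Also $e(\zeta)\prec e(\zeta^*)$. By Proposition \ref{square}(1),
\[
e(\zeta)\prec\gamma\prec\gamma^*.
\]
So $\{\zeta<\eta:e(\zeta)\prec\gamma^*\}$ is unbounded in $\eta$. By Proposition \ref{square}(1)
and the elementarity of $e$, it is a $\prec$-chain for $K$. This contradicts Proposition
\ref{square}(3).
\end{proof}

\begin{proposition}\label{lower}
If there is no inner model with a measurable cardinal, then $(*)$ always holds. So does its
analogue for cellularity.
\end{proposition}

\begin{proof}
We treat length; for cellularity, replace chains by disjoint families. We may assume that $\cD$
is uniform on an infinite $\kappa$. Put $\lambda_i=\Length(B_i)$, $L=\prod_i\lambda_i/\cD$ and
$\mu=\Length(\prod_iB_i/\cD)$. Suppose that $|L|>\mu$.

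If each $B_i$ has a chain of size $|\alpha_i|$, then $|\prod_i\alpha_i/\cD|\le\mu$. So the proper
initial segments of $L$ have size at most $\mu$, and $|L|=\cf(L)=\mu^+$. For almost all $i$ the
supremum $\lambda_i$ is not attained, so it is an uncountable limit cardinal. It is also regular
for almost all $i$, since otherwise $\cf(L)\le|\prod_i\cf(\lambda_i)/\cD|\le\mu$.

Suppose first that $\lambda_i\le\kappa$ for almost all $i$. By Theorem \ref{regular}, $\cD$ is
regular. Hence $|L|\le2^\kappa=|\omega^\kappa/\cD|\le\mu$, a contradiction.

So we may assume that $\lambda_i>\kappa^+$ for all $i$. Let $\theta$ be least such that
$\lambda_i\le\theta$ for almost all $i$. Then $\theta$ is a limit cardinal and $\mu\ge\theta$.
Since $\cf(L)>\theta$, the constants below $\theta$ are not cofinal in $L$. They would be cofinal
if $\lambda_i=\theta$ for almost all $i$. So $\lambda_i<\theta$ for almost all $i$, and $\theta$
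is singular.

Choose regular $\chi_i<\lambda_i$ lying above each constant below $\theta$, modulo $\cD$. Any
fewer than $\theta$ elements of $\prod_i\chi_i/\cD$ are bounded in it. So its cofinality exceeds
$\theta$. Hence $\mu>\theta$, and $\cf(L)>\theta^+$.

On the other hand, by covering, every element of $L$ is bounded by a function
$i\mapsto\sup(x\cap\lambda_i)$, where $x\in K$, $x\subseteq\theta$ and $|x|\le\kappa^+$. These
functions lie in $\prod_i\lambda_i$, and there are at most $\theta^+$ of them. So
$\cf(L)\le\theta^+$, a contradiction.
\end{proof}

A measurable cardinal is consistent with GCH if it is consistent at all. Thus Theorems \ref{main}
and \ref{regular}, with Propositions \ref{algebra} and \ref{lower}, give the following.

\begin{conclusion}\label{final}
The following are equiconsistent over ZFC.
\begin{enumerate}
\item[(a)] There is a measurable cardinal.
\item[(b)] There is a nonregular uniform ultrafilter on an infinite cardinal.
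\item[(c)] The inequality $(*)$ fails for some ultrafilter and some Boolean algebras.
\item[(d)] GCH holds, and there are a Boolean algebra $B$, whose length is the first inaccessible,
and an ultrafilter $\cD$ on some $\kappa$, such that
\[
\Length(B^\kappa/\cD)=\kappa\qquad\text{and}\qquad|\Length(B)^\kappa/\cD|=\kappa^+.
\]
\end{enumerate}
The same holds with cellularity in place of length.
\end{conclusion}

\begin{remark}
\begin{enumerate}
\item The first two paragraphs of the proof of Proposition \ref{lower} use only ZFC. They show, as
was already observed in \cite{MS}, that a failure of $(*)$ is always by exactly one cardinal, and
that almost all the $B_i$ have weakly inaccessible length. So in (d) neither the gap nor the length
of $B$ can be improved.
\item One measurable does not suffice for a failure of $(*)$ with $\kappa=\aleph_1$. The
ultrafilter would be uniform and nonregular, and by \cite{DD} this gives the consistency of an
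inaccessible stationary limit of measurables.
\item We have not determined the consistency strength of the corresponding inequalities for the
invariants treated in \cite{SS,Sh}.
\end{enumerate}
\end{remark}

\end{document}
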